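\documentclass[12pt,letterpaper]{amsart}
\usepackage{geometry}
\usepackage{mathpazo,setspace}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\Omega}
\newcommand{\Dc}{\overline{\Omega}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\dbars}{\overline{\partial}^{\ast}}
\newcommand{\zb}{\overline{z}}
\newcommand{\B}{\mathbf{B}}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\onehalfspace
\title[Hankel operators and compactness of $N_1$]{A short proof that Hankel
operators detect compactness of the $\dbar$-Neumann operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
By averaging H\"ormander's estimate over the translates of a Gaussian, we give
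a short proof of a theorem of \c{S}ahuto\u{g}lu and Zeytuncu: a smooth bounded
pseudoconvex Hartogs domain in $\C^2$ has compact $\dbar$-Neumann operator
exactly when every Hankel operator with symbol smooth up to the boundary is
compact. The proof works on every bounded pseudoconvex domain in $\C^n$, and so
answers a question of D'Angelo.
\end{abstract}
\maketitle

Throughout this note $\D$ is a bounded pseudoconvex domain in $\C^n$. We write
$\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the unweighted $L^2$ inner
product and norm of functions and forms on $\D$, with the convention
$|\sum_k u_k\,d\zb_k|^2=\sum_k|u_k|^2$. The operator $\dbar$ is taken in the
sense of distributions, with its maximal domain in $L^2$, and $\dbars$ is its
Hilbert space adjoint. By the work of H\"ormander \cite{Hormander65}, the
operator $\Box=\dbar\dbars+\dbars\dbar$ on $L^2_{(0,1)}(\D)$ has a bounded
inverse, the $\dbar$-Neumann operator $N_1$. Pairing the equation
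$\Box N_1f=f$ with $N_1f$ gives
\begin{equation}\label{EqnEnergy}
\|\dbar N_1f\|^2+\|\dbars N_1f\|^2=\langle f,N_1f\rangle .
\end{equation}
The Bergman projection $\B$ is the orthogonal projection of $L^2(\D)$ onto its
subspace $A^2(\D)$ of holomorphic functions. On $\Dom(\dbar)$ it satisfies
Kohn's formula $\mathbf{I}-\B=\dbars N_1\dbar$ \cite{Kohn63}. All of this can be
found in \cite{ChenShawBook,StraubeBook}.

A function $\psi\in L^\infty(\D)$ determines the Hankel operator
\[H_\psi:A^2(\D)\to L^2(\D),\qquad H_\psi h=\psi h-\B(\psi h).\]
If $N_1$ is compact, then so is $H_\psi$ for each $\psi\in C(\Dc)$
\cite[Proposition 4.1]{StraubeBook}. D'Angelo asked whether this implication
can be reversed (see \cite[Remark 2]{FuStraube01}):
\begin{quote}
\textit{If every continuous function on $\Dc$ is the symbol of a compact Hankel
operator, must $N_1$ be compact?}
\end{quote}
It makes no difference if one uses only symbols in $C^\infty(\Dc)$, by which we
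mean restrictions of smooth functions on $\C^n$, because these are dense in
$C(\Dc)$ and $\|H_\psi\|\leq\sup_\D|\psi|$.

For convex domains a positive answer is due to Fu and Straube
\cite{FuStraube98}. An example of \c{C}elik and \c{S}ahuto\u{g}lu
\cite{CelikSahutoglu12} shows that pseudoconvexity cannot be dropped. The work
closest to this note is that of \c{S}ahuto\u{g}lu and Zeytuncu
\cite[Theorem 1]{SahutogluZeytuncu}, who gave a positive answer for smooth
bounded pseudoconvex Hartogs domains in $\C^2$. They localize the Hankel
operators, separate variables, and use the theorem of Christ and Fu
\cite{ChristFu05} on magnetic Schr\"odinger operators, together with fine
potential theory, to arrive at Catlin's Property $(P)$.

\begin{remark}
For Hankel operators acting on $\dbar$-closed $(0,q)$-forms, $1\leq q\leq n-1$,
the corresponding question about $N_{q+1}$ was settled by \c{C}elik and
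\c{S}ahuto\u{g}lu \cite{CelikSahutoglu14}. They write a $\dbar$-closed
$(0,q+1)$-form as $\sum_k f_k\wedge d\zb_k$ with each $f_k$ $\dbar$-closed. As
they point out, this is in general impossible when $q=0$, which is the case
considered here.
\end{remark}

Our purpose is to give a short proof of the theorem of \c{S}ahuto\u{g}lu and
Zeytuncu. Symmetry, dimension, and boundary regularity play no part in the
argument, so we state the result without them.

\begin{theorem}\label{Thm1}
On any bounded pseudoconvex domain $\D\subset\C^n$ the following are equivalent.
\begin{itemize}
\item[(i)] $N_1$ is a compact operator on $L^2_{(0,1)}(\D)$.
\item[(ii)] $H_\psi:A^2(\D)\to L^2(\D)$ is compact for every
$\psi\in C^\infty(\Dc)$.
\end{itemize}
\end{theorem}

The idea is to use the Gaussian $e^{-t|z-a|^2}$ both as a weight and as a
symbol. With this weight, some solution of the $\dbar$-equation satisfies
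H\"ormander's estimate with constant $2/t$. Compactness of the Hankel operator
with this symbol shows that the unweighted minimal solution satisfies the same
estimate, up to an error that vanishes along weakly null sequences. The latter
solution does not depend on $a$. We can therefore integrate in $a$, which
removes the weight and keeps the small constant.

Several ingredients have a history. The weights $e^{-t|z|^2}$ with $t$ large are
those of Kohn \cite{Kohn73}, and obtaining compactness from weights with large
complex Hessian goes back to Catlin \cite{Catlin84}. Passing between minimal
solutions for different weights is familiar from, for instance,
\cite{BerndtssonCharpentier00}. Lemma \ref{LemMorrey} below is used in
\cite{CelikSahutoglu14}, as it is here, to lower the degree of a form. We do not
know of an earlier use of the averaging step in this problem.

The proof rests on three lemmas. The first two are textbook $L^2$ estimates,
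which hold whether or not $N_1$ is compact. We begin with H\"ormander's
existence theorem \cite[Lemma 4.4.1]{HormanderBook} for the function
$t|z-a|^2$, whose complex Hessian is $t$ times the identity.

\begin{lemma}[H\"ormander]\label{LemHormander}
Let $t>0$, $a\in\C^n$, and let $f\in L^2_{(0,1)}(\D)$ be $\dbar$-closed. Then
there is $v\in L^2(\D)$ with $\dbar v=f$ and
\[\int_\D|v|^2e^{-t|z-a|^2}dV(z)\leq\frac2t\int_\D|f|^2e^{-t|z-a|^2}dV(z).\]
\end{lemma}

On smooth domains, and thus in the setting of \cite{SahutogluZeytuncu}, the
next lemma is the Morrey--Kohn formula with its nonnegative boundary term
discarded \cite[Section 4.3]{ChenShawBook}. For general $\D$ see
\cite[Corollary 2.13]{StraubeBook}.

\begin{lemma}[Morrey--Kohn]\label{LemMorrey}
There is a constant $C$ such that the coefficients of every form
$u=\sum_ku_k\,d\zb_k$ in $\Dom(\dbar)\cap\Dom(\dbars)$ belong to $\Dom(\dbar)$
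and satisfy
\[\sum_{k=1}^n\|\dbar u_k\|^2\leq C\left(\|\dbar u\|^2+\|\dbars u\|^2\right).\]
\end{lemma}

The third lemma is the averaging argument.

\begin{lemma}\label{LemAverage}
Suppose that condition \textup{(ii)} of Theorem \ref{Thm1} holds. Let
$g_j\in\Dom(\dbar)$ be functions orthogonal to $A^2(\D)$ such that $g_j\to0$
weakly in $L^2(\D)$ and $\sup_j\|\dbar g_j\|<\infty$. Then $\|g_j\|\to0$.
\end{lemma}

\begin{proof}
Weakly convergent sequences are bounded, so we may assume that $\|g_j\|\leq1$
and $\|\dbar g_j\|\leq1$ for all $j$. Fix $t>0$. For $a\in\C^n$ put
$\psi_a(z)=e^{-t|z-a|^2}$ and
\[E_j(a)=\int_\D\left(|g_j|^2-\frac2t|\dbar g_j|^2\right)\psi_a\,dV.\]

First we keep $a$ fixed. Let $v_j$ be a solution of $\dbar v_j=\dbar g_j$ given
by Lemma \ref{LemHormander}. Since $\psi_a$ lies between two positive constants
on $\D$, the sequence $\{v_j\}$ is bounded in $L^2(\D)$. Hence the functions
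$h_j=g_j-v_j$ form a bounded sequence in $A^2(\D)$. The estimate in
Lemma \ref{LemHormander} and the pointwise identity
$|g_j|^2-|v_j|^2=2\re(g_j\overline{h_j})-|h_j|^2$ give
\[E_j(a)\leq\int_\D\left(|g_j|^2-|v_j|^2\right)\psi_a\,dV
\leq2\re\langle g_j,\psi_ah_j\rangle .\]
Because $g_j$ is orthogonal to $A^2(\D)$,
\[\langle g_j,\psi_ah_j\rangle=\langle g_j,H_{\psi_a}h_j\rangle
=\langle H_{\psi_a}^*g_j,h_j\rangle .\]
The operator $H_{\psi_a}^*$ is compact and $g_j\to0$ weakly, so
$\|H_{\psi_a}^*g_j\|\to0$. Consequently the positive parts
$E_j^+=\max\{E_j,0\}$ tend to zero at every point $a\in\C^n$.

Now we integrate in $a$. The functions $E_j^+$ are continuous, and
\[0\leq E_j^+(a)\leq\int_\D|g_j|^2\psi_a\,dV\leq e^{-t\dist(a,\D)^2}.\]
The right hand side is integrable over $\C^n$ since $\D$ is bounded. Moreover,
$\int_{\C^n}\psi_a(z)\,dV(a)=(\pi/t)^n$ for every $z$. By Fubini's theorem and
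dominated convergence,
\[\left(\frac\pi t\right)^n\left(\|g_j\|^2-\frac2t\|\dbar g_j\|^2\right)
=\int_{\C^n}E_j\,dV\leq\int_{\C^n}E_j^+\,dV\longrightarrow0
\quad\text{as }j\to\infty .\]
Thus $\limsup_j\|g_j\|^2\leq2/t$, and $t>0$ was arbitrary.
\end{proof}

It remains to pass from functions to forms.

\begin{proof}[Proof of Theorem \ref{Thm1}]
Recall that a bounded operator between Hilbert spaces is compact if and only if
it takes weakly null sequences to sequences that tend to zero in norm.

Assume (i), and let $\psi\in C^\infty(\Dc)$. If $h_j\to0$ weakly in $A^2(\D)$,
then $f_j=h_j\dbar\psi\to0$ weakly in $L^2_{(0,1)}(\D)$. Kohn's formula and
\eqref{EqnEnergy} give
\[\|H_\psi h_j\|^2=\|\dbars N_1f_j\|^2\leq\langle f_j,N_1f_j\rangle
\longrightarrow0,\]
so (ii) holds.

Conversely, assume (ii). Let $f_j\to0$ weakly in $L^2_{(0,1)}(\D)$ and put
$u_j=N_1f_j=\sum_ku_{jk}\,d\zb_k$. Then $u_j\to0$ weakly, and $\|\dbar u_j\|$
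and $\|\dbars u_j\|$ are bounded by \eqref{EqnEnergy}. Fix $k$ and write
\[u_{jk}=g_j+h_j,\qquad g_j=(\mathbf{I}-\B)u_{jk},\qquad h_j=\B u_{jk}.\]
Both $g_j$ and $h_j$ tend to zero weakly. By Lemma \ref{LemMorrey}, the forms
$\dbar g_j=\dbar u_{jk}$ are bounded in $L^2_{(0,1)}(\D)$, so
Lemma \ref{LemAverage} shows that $\|g_j\|\to0$. For the holomorphic part we use
the identity $\dbar H_{\zb_k}h_j=h_j\,d\zb_k$ and the compactness of
$H_{\zb_k}$:
\[\|h_j\|^2=\langle u_{jk},h_j\rangle=\langle u_j,\dbar H_{\zb_k}h_j\rangle
=\langle\dbars u_j,H_{\zb_k}h_j\rangle\longrightarrow0 .\]
Hence $\|u_{jk}\|\to0$ for $k=1,\ldots,n$. This means that $\|N_1f_j\|\to0$,
and (i) follows.
\end{proof}

\begin{remark}
The proof does not pass through Property $(P)$, and in this generality one
should not expect it to. A recent preprint of Wang, Yuan, and Zhang
\cite{WangYuanZhang} gives a smooth bounded pseudoconvex domain in $\C^3$ on
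which $N_1$ is compact, so that (ii) holds, although Property $(P)$ fails.
\end{remark}

\end{document}
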